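\documentclass[11pt]{article}
\title{W*-superrigidity of random right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cK{\mathcal{K}}
\newcommand\cF{\mathcal{F}}
\newcommand\cB{\mathcal{B}}
\newcommand\vt{\mathbin{\overline{\otimes}}}
\newcommand\gnp{G(n,p)}
\newcommand\oG{\overline{\Gamma}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Aut}{Aut}
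\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\maketitle

\begin{abstract}
We study the von Neumann algebra $L(W_\Gamma)$ of the right-angled Coxeter group of an Erd\H os--R\'enyi random graph $\Gamma$ on $n$ vertices.
Suppose the edge probability lies between $3(\log(n)/n)^{1/5}$ and $1-n^{-1}(\log(n)+\log(\log(n))+\omega(n))$, where $\omega(n)\to\infty$.
We prove that asymptotically almost surely $W_\Gamma$ is W*-superrigid: no other group has the same von Neumann algebra.
Further, this algebra has outer automorphism group $(\Z/2)^n$ and trivial fundamental group.
The upper bound is sharp, and it coincides with Day's threshold for a random right-angled Artin group to have finitely many outer automorphisms.
The proof goes through a criterion on $\Gamma$ that also gives explicit examples with ten generators.
\end{abstract}

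\section{Introduction}
A finite simplicial graph $\Gamma$, with vertex set $V$ and adjacency relation $\sim$, determines the \emph{right-angled Coxeter group}
\[W_\Gamma=\langle V\mid \text{$a^2=1$ for $a\in V$, and $ab=ba$ whenever $a\sim b$}\rangle.\]
A countable group $G$ determines the von Neumann algebra $L(G)$ generated by its left regular representation $(u_g)_{g\in G}$.
We call $G$ \emph{W*-superrigid} if every countable group $H$ with $L(H)\cong L(G)$ is isomorphic to $G$.

Passing to $L(G)$ can lose a great deal of information, and right-angled Coxeter groups are no exception.
For instance, the edgeless graph on four vertices gives the same algebra as the free group of rank two~\cite{Dykema}.
In this paper we show that such behavior is atypical: for almost every graph $\Gamma$, the group $W_\Gamma$ is W*-superrigid.
These groups are finitely presented, linear over $\Z$, and have the Haagerup property.

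\subsection{Background}
The first W*-superrigid groups with infinite conjugacy classes (\emph{icc} groups) were found by Ioana--Popa--Vaes~\cite{IPV}.
Further examples are due to Berbec--Vaes~\cite{BV}, Chifan--Ioana~\cite{CI}, Chifan--Ioana--Osin--Sun~\cite{CIOS} and Chifan--Davis--Drimbe~\cite{CDD}, among others.
The groups in these papers are all assembled from wreath products or wreath-like products.

The closest earlier work concerns graph products of von Neumann algebras.
Borst--Caspers--Chen~\cite{BCC}, Drimbe--Vaes~\cite{DV} and Horbez--Ioana~\cite{HI} recover the graph from such a product, for large classes of graphs, provided that the vertex algebras are diffuse.
This covers many right-angled Artin groups.
Those groups are never W*-superrigid, because $L(\Z)\cong L(\Z^2)$.
The vertex algebras of $L(W_\Gamma)$ are two-dimensional, so the same theorems do not recover its generators.
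Borst--Caspers~\cite{BC} determined when $L(W_\Gamma)$ is strongly solid, but we know of no earlier classification of these algebras for generic $\Gamma$, and of no earlier W*-superrigid infinite Coxeter group.

Our approach comes from the study of automorphisms of random right-angled Artin groups, begun by Charney--Farber~\cite{CF} and sharpened by Day~\cite{Day}.
Write $\lk(a)$ for the set of neighbors of $a$, and $\st(a)=\lk(a)\cup\{a\}$.
A vertex $a$ \emph{dominates} another vertex $b$ if $\lk(b)\subset\st(a)$, and $a$ is a \emph{star-cut-vertex} if $\Gamma\setminus\st(a)$ is disconnected.
These two configurations are the only sources of infinite outer automorphism groups, and Day located the thresholds for their disappearance.
As usual, $\gnp$ is the random graph on $n$ vertices with independent edges of probability $p=p(n)$, and \emph{a.a.s.}\ means with probability tending to $1$.
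Throughout, $\omega(n)$ is a sequence tending to $+\infty$.

\begin{theorem}[Day~\cite{Day}]\label{th:day}
Let $\Gamma\in\gnp$.
If both $np$ and $n(1-p)$ exceed $\log(n)+\log(\log(n))+\omega(n)$, then a.a.s.\ $\Gamma$ has no dominated vertices and no star-cut-vertices.
If
\[n(1-p)<\log(n)+\log(\log(n))-\omega(n),\]
then a.a.s.\ some vertex dominates one of its neighbors.
\end{theorem}

Domination also obstructs superrigidity.

\begin{fact}\label{fa:flexible}
If a vertex $a$ of $\Gamma$ dominates a neighbor $b$, then $W_\Gamma$ is not W*-superrigid.
\end{fact}

\begin{proof}
Write $W_S$ for the subgroup generated by $S\subset V$, and let $C=\lk(b)\setminus\{a\}$.
Then $W_\Gamma$ is the amalgam of $W_{V\setminus\{b\}}$ and $W_C\times\langle a,b\rangle$ over $W_C\times\langle a\rangle$.
Form $H$ by replacing $\langle a,b\rangle$ with a cyclic group of order four containing $a$.
The unitary $u_b\big((1+u_a)+i(1-u_a)\big)/2$ has square $u_a$, and its odd powers have trace zero.
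It gives a trace-preserving isomorphism $L(\Z/4)\cong L(\langle a,b\rangle)$ fixing $u_a$, and therefore $L(H)\cong L(W_\Gamma)$.
But $H$ has an element of order four and $W_\Gamma$ does not.
\end{proof}

\subsection{Statement of results}
We forbid Day's two configurations in the complement graph $\oG$, with small connected sets playing the part of single vertices.
A subset of $V$ is \emph{co-connected} if it induces a connected subgraph of $\oG$.
It is \emph{small} if it is co-connected and has between two and five elements.
For $S\subset V$, let $S^\perp=\bigcap_{s\in S}\lk(s)$.
This is what remains of $\oG$ after removing $S$ and all of its neighbors in $\oG$.
We call $\Gamma$ \emph{sturdy} if $V$ is co-connected, $|V|\geq 3$, and every small set $S$ satisfies:
\begin{itemize}
\item (\emph{no star separation}) $S^\perp$ is co-connected and $|S^\perp|\geq 3$;
\item (\emph{no domination}) every vertex outside $S$ has an $\oG$-neighbor in $S^\perp$.
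\end{itemize}
The second condition implies $S^{\perp\perp}=S$.
For example, $\Gamma$ is sturdy if $\oG$ is a cycle of length at least ten.

There are two main theorems, one about sturdy graphs and one about their abundance.

\begin{theorem}\label{th:main}
Let $\Gamma$ be sturdy, let $W=W_\Gamma$, and let $M=L(W)$.
\begin{enumerate}
\item If $H$ is a countable group with canonical unitaries $(u'_k)_{k\in H}$ and $\theta\colon M\to L(H)$ is an isomorphism, then
\[\theta(u_g)=\chi(g)\,y\,u'_{\delta(g)}\,y^*\]
for some isomorphism $\delta\colon W\to H$, character $\chi$ of $W$, and unitary $y\in L(H)$.
In particular, $W$ is W*-superrigid.
\item $\Out(M)\cong\{\pm1\}^V\rtimes\Aut(\Gamma)$.
\item $M$ has trivial fundamental group: it is not isomorphic to $zMz$ for any projection $z\neq 1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:random}
The graph $\Gamma\in\gnp$ is a.a.s.\ sturdy if
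\begin{equation}\label{eq:range}
3\Big(\frac{\log(n)}{n}\Big)^{1/5}\leq p\leq 1-\frac{\log(n)+\log(\log(n))+\omega(n)}{n}.
\end{equation}
\end{theorem}

We prove Theorem~\ref{th:main} in \S\ref{se:algebras} and Theorem~\ref{th:random} in \S\ref{se:random}.
Together they give the result announced in the title.

\begin{corollary}
Let $\Gamma\in\gnp$.
If $p$ satisfies~\eqref{eq:range}, then a.a.s.\ $W_\Gamma$ is W*-superrigid, $\Out(L(W_\Gamma))\cong(\Z/2)^n$, and $L(W_\Gamma)$ has trivial fundamental group.

On the other hand, if
\[p>1-\frac{\log(n)+\log(\log(n))-\omega(n)}{n},\]
then a.a.s.\ $W_\Gamma$ is not W*-superrigid.
\end{corollary}

\begin{proof}
By a theorem of Wright~\cite{Wright}, $\Aut(\Gamma)$ is a.a.s.\ trivial when $np-\log(n)$ and $n(1-p)-\log(n)$ both tend to infinity.
So the first statement follows from Theorems~\ref{th:main} and~\ref{th:random}.
The second follows from Theorem~\ref{th:day} and Fact~\ref{fa:flexible}.
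\end{proof}

\begin{remark}
We do not claim that the lower bound in~\eqref{eq:range} is sharp.
We leave open what happens between it and Day's lower threshold.
\end{remark}

To prove Theorem~\ref{th:main}, we classify the couplings of $W$ with itself, in the sense of Ishan--Peterson--Ruth~\cite{IPR}; see also~\cite{DV}.
We show that a coupling matches up the parabolic subgroups of small type, and we rebuild the Cayley graph of $W$ from this matching.
The general plan is borrowed from measure equivalence, where it was used by Furman~\cite{Furman}, Kida~\cite{Kida} and Horbez--Huang~\cite{HH}.
Here the matching is given by projections that are not known in advance to commute.
The use of Vaes's theorem on amalgams~\cite{Vaes} to locate commuting subalgebras in a graph product follows~\cite{BCC,HI}.
The passage from couplings to superrigidity uses the comultiplication and the height criterion of~\cite{IPV}.

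\subsection{Conventions}
We write $W=W_\Gamma$ and $M=L(W)$, and $S+v$, $S-v$ for adding or removing a vertex.
A \emph{parabolic} subgroup is a conjugate $P=gW_Sg^{-1}$.
Its \emph{type} $S$ can be read off in the abelianization, and its \emph{rank} is $|S|$.
We set $P^\perp=gW_{S^\perp}g^{-1}$, and call $P$ \emph{small} if its type is small.
We use the following standard facts~\cite{AM,Cornulier,Davis}.
\begin{enumerate}
\item[(P1)] Intersections of parabolic subgroups are parabolic.
If a parabolic subgroup of type $C$ lies in $hW_Ah^{-1}$, then $C\subset A$ and the subgroup is $kW_Ck^{-1}$ for some $k\in hW_A$.
\item[(P2)] The normalizer of a parabolic subgroup $P$ is $N(P)=P\times P^\perp$.
\item[(P3)] If $S$ is co-connected and $|S|\geq3$, then $W_S$ is icc and nonamenable.
\item[(P4)] Finitely many cosets $h_iW_{S_i}$ that meet pairwise have a common element. (They are convex in the Cayley graph, which is a median graph.)
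\end{enumerate}
A parabolic subgroup is \emph{essential} if it has no proper parabolic subgroup of finite index.
Equivalently, each vertex of its type has an $\oG$-neighbor in its type.

A \emph{partition of unity} is a family of pairwise orthogonal projections with sum $1$.
The right regular representation is $\rho(h)\delta_k=\delta_{kh^{-1}}$, and $\epsilon_k$ is the projection of $\ell^2W$ onto $\C\delta_k$.

\section{Couplings}
In this section $\Gamma$ is arbitrary.
A \emph{coupling} is a von Neumann algebra $\cN$ with two commuting unitary representations $\pi_1,\pi_2\colon W\to\mathcal U(\cN)$ such that, for each $i$, there is an isomorphism
\[\cN\cong B_i\vt\cB(\ell^2W)\quad\text{carrying $\pi_i$ to $1\otimes\rho$},\]
where $B_i$ is a tracial von Neumann algebra with separable predual.
Write $\alpha_g$ and $\gamma_h$ for conjugation by $\pi_1(g)$ and $\pi_2(h)$.
The definition is symmetric, so each statement below has a \emph{mirror} statement in which $\pi_1$ and $\pi_2$ are exchanged.

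\subsection{Supports of parabolic subgroups}
We identify $\cN$ with $B\vt\cB(\ell^2W)$, where $B=B_2$.
The commutant of $\pi_2(W)$ in $\cN$ is the tracial algebra $\cM=B\vt M$, and it contains $\pi_1(W)$.
For subgroups $P,Q\leq W$, let $\cN(P,Q)$ be the commutant of $\pi_1(P)\cup\pi_2(Q)$ in $\cN$.
For positive $x\in\cN(1,Q)$, set
\[\Sigma_Q(x)=\sum_{h\in W/Q}\gamma_h(x),\]
an element of the extended positive cone of $\cM$.
The algebra $\cN(1,Q)$ is the basic construction for $B\vt L(Q)\subset\cM$, and $\Tr_Q=\tau\circ\Sigma_Q$ is its canonical faithful normal semifinite trace.

Call $x$ \emph{$Q$-summable} if $\Sigma_Q(x)$ is bounded.
Let $f(P,Q)$ be the supremum of the supports of the $Q$-summable positive elements of $\cN(P,Q)$.
Let $f'(P,Q)$ be the mirror notion, defined by the positive $y\in\cN(P,Q)$ for which $\sum_{g\in W/P}\alpha_g(y)$ is bounded.
In both, the first argument refers to $\pi_1$.
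Note that $f(P,W)=1$.
Also $f(1,1)=1$, since each $1\otimes\epsilon_k$ is summable, and likewise $f'(1,1)=1$.

\begin{lemma}\label{le:f}
Let $P,P',Q,Q'$ be subgroups of $W$.
\begin{enumerate}
\item $f(P,Q)$ is central in $\cN(P,Q)$.
\item If $P'\leq P$ and $Q\leq Q'$, then $f(P,Q)\leq f(P',Q')$.
If $Q$ has finite index in $Q'$, then $f(P,Q)=f(P,Q')$.
\item $f(P,Q)f(P,Q')=f(P,Q\cap Q')$.
\item If $f(P,Q)f'(P',Q)\neq0$, then $P\cap P'$ has finite index in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x\in\cN(P,Q)$ be positive with $\Tr_Q(x)<\infty$.
Then $X=\Sigma_Q(x)$ is an integrable operator affiliated with $\cM$ and commuting with $\pi_1(P)$.
Its spectral projections $z_k=1_{[0,k]}(X)$ increase to $1$.
The elements $z_kxz_k$ are $Q$-summable and converge strongly to $x$.
So $f(P,Q)$ is also the supremum of the supports of the positive elements of finite trace in $\cN(P,Q)$.
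That family is invariant under conjugation by unitaries of $\cN(P,Q)$.

(2) If $x\in\cN(P,Q)$ is $Q$-summable, then $\sum_{h\in Q'/Q}\gamma_h(x)$ is a $Q'$-summable element of $\cN(P',Q')$ that majorizes $x$.
If the index is finite, every $Q'$-summable element is $Q$-summable.

(3) Put $f_0=f(P,Q\cap Q')$.
It lies under both factors, by (2).
Take a $Q$-summable $x\in\cN(P,Q)$ and a $Q'$-summable $x'\in\cN(P,Q')$.
Since $Q/(Q\cap Q')$ injects into $W/Q'$,
\[\sum_{h\in Q/(Q\cap Q')}\gamma_h(xx'x)\leq\|\Sigma_{Q'}(x')\|\,\|x\|\,x.\]
So $xx'x$ is $(Q\cap Q')$-summable, and $(1-f_0)xx'=0$.
By (1), $f_0$ commutes with $x$, so $x(1-f_0)x'=0$.
Varying $x$ and $x'$ gives $f(P,Q)(1-f_0)f(P,Q')=0$, as required.

(4) There are positive $x\in\cN(P,Q)$ and $y\in\cN(P',Q)$ with $xy\neq0$, such that $x$ is $Q$-summable and $\sum_{g\in W/P'}\alpha_g(y)\leq1$.
The functional $\varphi=\Tr_Q(x\,\cdot\,x)$ on $\cN(1,Q)$ is positive, finite, and invariant under $\alpha_g$ for $g\in P$.
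Also $\varphi(y)>0$.
Summing over $g\in P/(P\cap P')$ gives $[P:P\cap P']\,\varphi(y)\leq\varphi(1)$.
\end{proof}

From now on $P$ and $Q$, with any decorations, denote parabolic subgroups.
Define
\[e(P,Q)=f(P,Q)-\bigvee_{Q'\lneq Q}f(P,Q').\]
By Lemma~\ref{le:f}(3) and (P1), these projections are pairwise orthogonal for fixed $P$.
By induction on the rank, $f(P,Q)=\sum_{Q'\leq Q}e(P,Q')$.
So $e(P,\cdot)$ is a partition of unity.
By Lemma~\ref{le:f}(2), $e(P,Q)=0$ unless $Q$ is essential.
The construction is equivariant:
\begin{equation}\label{eq:equivariant}
\alpha_g\gamma_h(e(P,Q))=e(gPg^{-1},hQh^{-1}).
\end{equation}
The mirror construction gives a partition of unity $e'(\cdot,Q)$ for each $Q$.

\begin{lemma}\label{le:local}
\begin{enumerate}
\item Suppose a projection $x\in\cN(P,Q_0)$ satisfies $x\leq f(P,Q_0)$.
Then $x$ commutes with every $e(P,Q)$, and $xe(P,Q)=0$ unless $Q\leq Q_0$.
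\item $e(P,Q)\leq f(N(P),N(Q))$.
\item If $P'\leq P$, then $e(P,Q)$ and $e(P',Q')$ commute, and their product is zero unless $Q'\leq Q$.
\item If $P'\leq N(P)$, then $e(P,Q)$ and $e(P',Q')$ commute, and their product is zero unless $Q'\leq N(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $xf(P,Q)=xf(P,Q_0\cap Q)$.
This is self-adjoint, because $f(P,Q_0\cap Q)$ is central in an algebra containing $x$.
So $x$ commutes with each $f(P,Q)$, hence with each $e(P,Q)$.
The last assertion holds because $f(P,Q_0)e(P,Q)=0$ unless $Q\leq Q_0$.

(2) By~\eqref{eq:equivariant}, $e(P,Q)$ lies in $\cN(N(P),N(Q))$, and its translates by $W/N(Q)$ are orthogonal.

For (3) and (4), apply (1) to $x=e(P,Q)$ and the subgroup $P'$.
Take $Q_0=Q$ for (3) and $Q_0=N(Q)$ for (4).
\end{proof}

\subsection{Commuting subgroups}
We recall two notions for a subalgebra $\cP\subset z\cM z$, where $z$ is a projection, and a unital subalgebra $\cM_0\subset\cM$.
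Following Popa~\cite{Popa}, write $\cP\prec\cM_0$ if there are a normal $*$-homomorphism $\phi\colon\cP\to M_m(\cM_0)$ and a nonzero row $r\in M_{1,m}(z\cM)$ with $ar=r\phi(a)$ for all $a\in\cP$.
The algebra $\cP$ is \emph{amenable relative to} $\cM_0$ if the $\cM$-$\cP$-bimodule $L^2(\cM)z$ is weakly contained in $(L^2\cM\otimes_{\cM_0}L^2\cM)z$; see~\cite[\S2]{PV}.

\begin{theorem}[Vaes]\label{th:vaes}
Let $\cM=\cM_1*_{\cM_0}\cM_2$ be a tracial amalgamated free product with separable predual, and let $\cP,\cR\subset z\cM z$ be commuting subalgebras.
If $\cP\not\prec\cM_1$ and $\cP\not\prec\cM_2$, then $\cR$ is amenable relative to $\cM_0$.
\end{theorem}

\begin{proof}
By~\cite[Corollary~F.14]{BO}, $\cP$ has an abelian subalgebra $\mathcal A$ with $\mathcal A\not\prec\cM_1$ and $\mathcal A\not\prec\cM_2$.
Let $\mathcal Q\supset\mathcal A\cup\cR$ be generated by its normalizer in $z\cM z$.
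For amenable $\mathcal A$, Theorem~A of~\cite{Vaes} states that $\mathcal A\prec\cM_0$, or $\mathcal Q\prec\cM_i$ for some $i$, or $\mathcal Q$ is amenable relative to $\cM_0$.
The first two alternatives are excluded by the choice of $\mathcal A$.
\end{proof}

\begin{proposition}\label{pr:gap}
If $P^\perp$ is nonamenable and $e(P,Q)\neq0$, then $Q^\perp$ is nonamenable.
\end{proposition}

\begin{proof}
Let $A$ be the type of $Q$, and suppose that $W_{A^\perp}$ is amenable.
Then $A\neq\varnothing$.
Let $z$ be the sum of $e(P,Q')$ over all $Q'$ of type $A$.
By~\eqref{eq:equivariant}, $z$ is a nonzero projection in $\cM$ that commutes with $\pi_1(P\times P^\perp)$.
Let $\cP$ and $\cR$ be generated by $\pi_1(P)z$ and $\pi_1(P^\perp)z$, and write $\cM_C=B\vt L(W_C)$.

We claim that $\cP\prec\cM_C$ implies $A\subset C$.
Take $r$ and $\phi$ as in the definition, and let $j\in\cN(1,W_C)$ be the projection onto $L^2(\cM_C)$.
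Then $x=r(1\otimes j)r^*$ lies in $\cN(P,W_C)$ and is supported under $z$.
Moreover $\Sigma_{W_C}(x)=rr^*$ is bounded and nonzero.
So $zf(P,W_C)\neq0$, and $W_C$ contains a parabolic subgroup of type $A$.
The claim follows from (P1).

Let $w\in A$.
Since $Q$ is essential, $A$ is contained in neither $V-w$ nor $\st(w)$.
Applying Theorem~\ref{th:vaes} to
\[\cM=\cM_{V-w}*_{\cM_{\lk(w)}}\cM_{\st(w)}\]
shows that $\cR$ is amenable relative to $\cM_{\lk(w)}$.

For a unitary representation $\kappa$ of $W$, let $\cK(\kappa)$ be the $\cM$-bimodule $\mathcal H_\kappa\otimes L^2(\cM)$, in which $b\otimes u_g$ acts on the left by $\kappa(g)\otimes(b\otimes u_g)$ and the right action is on the second factor.
This construction preserves weak containment, and it satisfies
\[\cK(\kappa)\otimes_\cM\cK(\kappa')\cong\cK(\kappa\otimes\kappa'),\qquad
\cK(\ell^2(W/W_C))\cong L^2\cM\otimes_{\cM_C}L^2\cM.\]
With $\kappa_w=\ell^2(W/W_{\lk(w)})$, we have shown that $L^2(\cM)z$ is weakly contained in $\cK(\kappa_w)z$.
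Tensoring on the left, $\cK(\kappa)z$ is weakly contained in $\cK(\kappa\otimes\kappa_w)z$ for every $\kappa$.
By induction, $L^2(\cM)z$ is weakly contained in $\cK(\kappa)z$ for $\kappa=\bigotimes_{w\in A}\kappa_w$.

This $\kappa$ is a permutation representation.
By (P1), its point stabilizers are parabolic with types inside $A^\perp$, so they are amenable.
Hence $\kappa$ is weakly contained in the regular representation, and the $\cM$-$\cR$-bimodule $L^2(\cM)z$ is weakly contained in $\cK(\ell^2W)z\cong L^2(\cN)z$.

The vector $z\in L^2(\cM)z$ is fixed under conjugation by $\pi_1(P^\perp)$.
So $L^2(\cN)$ has almost invariant unit vectors for this action, and a limit of their vector states is a state on $\cN$ invariant under $\alpha_g$ for all $g\in P^\perp$.
Restrict it to the copy of $\ell^\infty(W)$ given by the decomposition $\cN\cong B_1\vt\cB(\ell^2W)$.
The result is a $P^\perp$-invariant mean on $W$, so $P^\perp$ is amenable.
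This is a contradiction.
\end{proof}

\section{Rigidity for sturdy graphs}
In this section $\Gamma$ is sturdy.
Our aim is the following description of couplings.

\begin{theorem}\label{th:coupling}
Every coupling has a partition of unity $d(h,\sigma)$, indexed by $W\times\Aut(\Gamma)$, such that
\[\gamma_k(d(h,\sigma))=d(kh,\sigma)\quad\text{and}\quad\alpha_g(d(h,\sigma))=d(h\sigma(g)^{-1},\sigma)\]
for all $g,h,k\in W$.
\end{theorem}

The proof is at the end of \S\ref{se:blocks}.

\subsection{Matching small parabolic subgroups}

\begin{lemma}\label{le:match}
If $P$ is small, then $e(P,Q)\leq e'(P,Q)$ for all $Q$.
\end{lemma}

\begin{proof}
It suffices to show that $e(P,Q)e'(P_1,Q)\neq0$ forces $P_1=P$.
Let $S$ and $S_1$ be the types of $P$ and $P_1$.
The groups $P$ and $N(P)$ are essential.
So Lemma~\ref{le:f}(4) gives $P\leq P_1$.
By Lemma~\ref{le:local}(2) and its mirror, we also have $f(N(P),N(Q))f'(N(P_1),N(Q))\neq0$, and so $N(P)\leq N(P_1)$.
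Thus
\[S\subset S_1,\qquad S_1^\perp\subset S^\perp\subset S_1\cup S_1^\perp.\]
The group $P^\perp$ is nonamenable by (P3).
By Proposition~\ref{pr:gap} and its mirror, so are $Q^\perp$ and $P_1^\perp$.
In particular $S_1^\perp\neq\varnothing$.
Since $S^\perp$ is co-connected and meets $S_1^\perp$, it lies in $S_1^\perp$.
Therefore $S_1\subset S^{\perp\perp}=S$, and $P_1=P$.
\end{proof}

\begin{proposition}\label{pr:rank}
If $P$ is small and $e(P,Q)\neq0$, then $Q$ is small of the same rank, and $e(P,Q)=e'(P,Q)$.
\end{proposition}

\begin{proof}
The equality follows from the first assertion, by Lemma~\ref{le:match} and its mirror.
We prove the first assertion and its mirror together, by induction on the rank $k$ of $P$.
Put $z=e(P,Q)$, so that $z\leq e'(P,Q)$.

First we show that $Q$ contains a small parabolic subgroup $Q_0$ of rank $k$.
Suppose $k=2$.
Since $f'(1,1)=1$ and $P$ is infinite, Lemma~\ref{le:f}(4) gives $f(P,1)=0$.
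So $Q$ is essential and nontrivial, and $Q_0$ exists.

Suppose $k\geq3$.
Choose a small $P'\leq P$ of rank $k-1$, and choose $Q'$ with $ze(P',Q')\neq0$.
Then $Q'\leq Q$, and by induction $Q'$ is small of rank $k-1$.
Lemma~\ref{le:match} gives $e'(P,Q)e'(P',Q')\neq0$.
If $Q\leq N(Q')$, the mirror of Lemma~\ref{le:local}(4) would give $P\leq N(P')$.
That is false, as the type of $P$ is co-connected and strictly contains the type of $P'$.
So the type of $Q$ has a vertex outside $A'\cup A'^\perp$, where $A'$ is the type of $Q'$.
Adding this vertex to $A'$ gives the type of a suitable $Q_0$.

Now choose $P_0$ with $ze'(P_0,Q_0)\neq0$.
The mirror of Lemma~\ref{le:local}(3) gives $P_0\leq P$.
The mirror of the first step, applied to $Q_0$, shows that $P_0$ has rank at least $k$.
So $P_0=P$.
Since $e'(P,Q_0)\leq e(P,Q_0)$, we get $e(P,Q)e(P,Q_0)\neq0$, and $Q=Q_0$.
\end{proof}

In particular, for distinct small subgroups $P$ and $P'$ and any $Q$,
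\begin{equation}\label{eq:injective}
e(P,Q)e(P',Q)=0.
\end{equation}

\subsection{Blocks}\label{se:blocks}
A \emph{block of type} $w$ is a coset $\beta=hW_{V-w}$.
Its stabilizer under left translation is $W_\beta=hW_{V-w}h^{-1}$.
We will attach to each vertex $v$ a partition of unity indexed by blocks.

Let $\cF_v$ be the family of small sets $S$ with $|S|=2$ and $v\notin S\cup S^\perp$.
Say that $S,T\in\cF_v$ are \emph{orthogonal} if $T\subset S^\perp$.

\begin{lemma}\label{le:Fv}
Let $v\in V$.
\begin{enumerate}
\item $\cF_v$ is nonempty, and each member is orthogonal to some other member.
\item Any two members of $\cF_v$ are orthogonal, or are both orthogonal to a third.
\item Every vertex $s\neq v$ lies in $S\cup(S+v)^\perp$ for some $S\in\cF_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following observation: if $U$ is small and $v\notin U\cup U^\perp$, then $U^\perp$ contains a member of $\cF_v$.
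Indeed, $v$ has an $\oG$-neighbor $y\in U^\perp$, and $y$ has an $\oG$-neighbor $y'\in U^\perp$.
Then $\{y,y'\}\in\cF_v$.

Let $s$ be an $\oG$-neighbor of $v$.
If $v$ were the only $\oG$-neighbor of $s$, then $v$ would have another $\oG$-neighbor $t$, and $s$ would violate the domination condition for $\{v,t\}$.
So $s$ belongs to a member of $\cF_v$.
This proves that $\cF_v$ is nonempty, and it proves (3) for $s\not\sim v$.
The rest of (1) follows from the observation.

If $S,T\in\cF_v$ are not orthogonal, then $S\cup T$ is small.
The observation for $U=S\cup T$ gives (2).

Finally let $s\sim v$, and take any $S\in\cF_v$.
If $s\in S\cup S^\perp$, we are done.
Otherwise $S+s$ is small, and the observation gives $T\in\cF_v$ with $s\in(T+v)^\perp$.
\end{proof}

Suppose $Q=hW_Ah^{-1}$ lies in $Q_1$, and exactly one vertex $w$ of the type of $Q_1$ is outside $A\cup A^\perp$.
In that case we define
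\[\beta(Q,Q_1)=hW_{V-w}.\]
This does not depend on $h$, because $N(W_A)\leq W_{V-w}$.

For $S\in\cF_v$, the set $S+v$ is small.
By Lemma~\ref{le:local}(3) and Proposition~\ref{pr:rank}, $\beta(Q,Q_1)$ is defined whenever $e(W_S,Q)e(W_{S+v},Q_1)\neq0$.
So we get a partition of unity
\begin{equation}\label{eq:b}
b_v(\beta)=\sum_{\beta(Q,Q_1)=\beta}e(W_S,Q)\,e(W_{S+v},Q_1),
\end{equation}
and $\gamma_h(b_v(\beta))=b_v(h\beta)$.

\begin{lemma}\label{le:independent}
The projection $b_v(\beta)$ does not depend on the choice of $S\in\cF_v$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:Fv}(2), it suffices to compare orthogonal $S,T\in\cF_v$.
The set $U=S\cup T+v$ is small, with five elements.
The partitions $e(W_S,\cdot)$, $e(W_T,\cdot)$ and $e(W_U,\cdot)$ commute by Lemma~\ref{le:local}.
Suppose that
\[e(W_S,Q)\,e(W_T,Q')\,e(W_U,Q_2)\neq0,\]
and let $A$, $A'$ and $C$ be the types of $Q$, $Q'$ and $Q_2$.
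These are small sets with two, two and five elements.
We have $Q,Q'\leq Q_2$ and $Q'\leq N(Q)$.
By (P1) and (P2), there is a single $h$ with $Q=hW_Ah^{-1}$ and $Q'=hW_{A'}h^{-1}$, and either $A'=A$ or $A'\subset A^\perp$.
The first case is excluded by~\eqref{eq:injective}.
So $C=A\cup A'+w$ for some vertex $w$.
Since $C$ is co-connected, $w$ lies in neither $A^\perp$ nor $A'^\perp$.
Thus $\beta(Q,Q_2)$ and $\beta(Q',Q_2)$ are both defined and equal to $hW_{V-w}$.
Summing, we get
\begin{equation}\label{eq:switch}
\sum_{\beta(Q,Q_2)=\beta}e(W_S,Q)e(W_U,Q_2)=\sum_{\beta(Q',Q_2)=\beta}e(W_T,Q')e(W_U,Q_2).
\end{equation}

The partitions for $W_S\leq W_{S+v}\leq W_U$ also commute.
If
\[e(W_S,Q)\,e(W_{S+v},Q_1)\,e(W_U,Q_2)\neq0,\]
then $Q\leq Q_1\leq Q_2$.
Both $\beta(Q,Q_1)$ and $\beta(Q,Q_2)$ are defined, so they are equal.
Hence the left side of~\eqref{eq:switch} is the sum~\eqref{eq:b} for $S$.
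In the same way, the right side is the sum for $T$.
\end{proof}

\begin{lemma}\label{le:blocks}
Let $v$ and $v'$ be distinct vertices, and let $\beta$ and $\beta'$ be blocks.
\begin{enumerate}
\item $\alpha_{v'}(b_v(\beta))=b_v(\beta)$.
\item $\alpha_v(b_v(\beta))$ is orthogonal to $b_v(\beta)$.
\item $b_v(\beta)$ commutes with $b_{v'}(\beta')$.
If their product is nonzero, then $\beta$ and $\beta'$ intersect and have different types.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{le:Fv}(3), we may choose $S$ in~\eqref{eq:b} so that $v'$ normalizes both $W_S$ and $W_{S+v}$.
Now apply~\eqref{eq:equivariant}.

(2) Given $Q_1$ and $\beta$, at most one $Q$ appears in~\eqref{eq:b}.
To see this, write $Q_1=hW_{A+w}h^{-1}$, $Q=hW_Ah^{-1}$ and $\beta=hW_{V-w}$.
The data $Q_1$ and $\beta$ determine $w$ and $A$.
They determine $h$ up to right multiplication by
\[N(W_{A+w})\cap W_{V-w}=W_{A\cup(A+w)^\perp},\]
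which normalizes $W_A$.

Applying $\alpha_v$ to~\eqref{eq:b} replaces $W_S$ by the different subgroup $vW_Sv$ and leaves $W_{S+v}$ unchanged.
Therefore $b_v(\beta)\,\alpha_v(b_v(\beta))$ is a sum of terms
\[e(W_S,Q)\,e(vW_Sv,Q)\,e(W_{S+v},Q_1),\]
and these vanish by~\eqref{eq:injective}.

(3) By (1), $b_v(\beta)$ lies in $\cN(W_{V-v},W_\beta)$.
Its translates by $W/W_\beta$ are orthogonal, so $b_v(\beta)\leq f(W_{V-v},W_\beta)$.
By Lemma~\ref{le:Fv}(1), $\cF_{v'}$ has two disjoint members, so we can choose $T\in\cF_{v'}$ with $v\notin T$.
Then $W_T$ and $W_{T+v'}$ lie in $W_{V-v}$.
By Lemma~\ref{le:local}(1), $b_v(\beta)$ commutes with $e(W_T,\cdot)$ and $e(W_{T+v'},\cdot)$, hence with $b_{v'}(\beta')$.

If the product is nonzero, the same lemma gives $Q\leq Q_1\leq W_\beta$ with $\beta(Q,Q_1)=\beta'$.
The type of $Q_1$ contains the type of $\beta'$ and omits the type of $\beta$, so these differ.
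By (P1), $Q=hW_Ah^{-1}$ for some $h\in\beta$, and this $h$ also lies in $\beta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:coupling}]
The partitions $b_v$ commute, so the products $\prod_vb_v(\beta_v)$ form a partition of unity.
In a nonzero product, the blocks $\beta_v$ meet pairwise and have distinct types.
By (P4) they have a common element $h$, which is unique because $\bigcap_wW_{V-w}=1$.
So the projections
\[d(h,\sigma)=\prod_{v\in V}b_v\big(hW_{V-\sigma(v)}\big),\]
for $h\in W$ and $\sigma$ a permutation of $V$, form a partition of unity.
Clearly $\gamma_k(d(h,\sigma))=d(kh,\sigma)$.

Fix $s\in V$.
The blocks $hW_{V-\sigma(v)}$ with $v\neq s$ intersect in $\{h,h\sigma(s)\}$.
Therefore
\[\prod_{v\neq s}b_v\big(hW_{V-\sigma(v)}\big)=d(h,\sigma)+d(h\sigma(s),\sigma).\]
By Lemma~\ref{le:blocks}(1), $\alpha_s$ fixes the left side.
By Lemma~\ref{le:blocks}(2), $\alpha_s(d(h,\sigma))$ is orthogonal to $d(h,\sigma)$.
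So $\alpha_s(d(h,\sigma))\leq d(h\sigma(s),\sigma)$, and equality holds because $\alpha_s$ is an involution.

If $d(h,\sigma)\neq0$ and $s\sim t$, then $\alpha_s\alpha_t=\alpha_t\alpha_s$ shows that $\sigma(s)$ and $\sigma(t)$ commute.
So $\sigma\in\Aut(\Gamma)$.
The formula for $\alpha_g$ follows by writing $g$ as a product of generators.
\end{proof}

\subsection{From couplings to isomorphisms}\label{se:algebras}
A \emph{fundamental domain} for $\pi_i$ is a projection whose conjugates under $\pi_i(W)$ form a partition of unity.
If $\Tr$ is a normal trace on $\cN$, then any two fundamental domains $d$ and $d'$ for $\pi_2$ have the same trace:
\[\Tr(d)=\sum_h\Tr(d\,\gamma_h(d'))=\sum_h\Tr(\gamma_{h^{-1}}(d)\,d')=\Tr(d').\]
The same holds for $\pi_1$.

\begin{lemma}\label{le:untwist}
Suppose that in a coupling $B$ is a factor and $\pi_1(W)'\cap\cM=\C$.
Then there are a unitary $\Omega\in\cM$, an element $\sigma\in\Aut(\Gamma)$ and a homomorphism $c\colon W\to\mathcal U(B)$ with
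\[\pi_1(g)=\Omega\,(c(g)\otimes u_{\sigma(g)})\,\Omega^*.\]
\end{lemma}

\begin{proof}
Each sum $\sum_hd(h,\sigma)$ lies in $\pi_1(W)'\cap\cM$, so exactly one of them is nonzero.
For that $\sigma$, the projections $d(1,\sigma)$ and $1\otimes\epsilon_1$ are fundamental domains for $\pi_2$.
They have the same finite trace in the factor $\cN$, so there is $y\in\cN$ with $y^*y=1\otimes\epsilon_1$ and $yy^*=d(1,\sigma)$.
Then $\Omega=\sum_h\gamma_h(y)$ is a unitary in $\cM$, and $\Omega^*d(h,\sigma)\Omega=1\otimes\epsilon_{h^{-1}}$.
By Theorem~\ref{th:coupling}, the unitaries $\Omega^*\pi_1(g)\Omega$ and $1\otimes u_{\sigma(g)}$ permute the projections $1\otimes\epsilon_k$ in the same way.
Their quotient lies in $\cM\cap(B\vt\ell^\infty(W))=B\otimes1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By (P3), $W$ is icc and $M$ is a $\mathrm{II}_1$ factor.

(1) Identify $M$ with $L(H)$ by $\theta$.
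Then $H$ is icc, and $\ell^2W=L^2(M)=\ell^2H$.
Let $\Delta\colon M\to M\vt M$ be the comultiplication $\Delta(u'_k)=u'_k\otimes u'_k$.
Let $\epsilon'_k$ be the projection of $L^2(M)$ onto $\C u'_k$.
The unitary $Z=\sum_{k\in H}u'_k\otimes\epsilon'_k$ lies in $\cN=M\vt\cB(\ell^2W)$ and satisfies $\Delta(x)=Z(1\otimes x)Z^*$.
Since the left and right regular representations are equivalent, $\pi_1(g)=\Delta(u_g)$ and $\pi_2=1\otimes\rho$ make $\cN$ a coupling.
Nontrivial elements of $H\times H$ have infinite orbits under diagonal conjugation, so $\Delta(M)'\cap(M\vt M)=\C$.
Lemma~\ref{le:untwist} gives
\[\Delta(u_g)=\Omega\,(c(g)\otimes u_{\sigma(g)})\,\Omega^*.\]

For $x=\sum_kx_ku'_k$, let $\hgt(x)=\max_k|x_k|$.
The Cauchy--Schwarz inequality gives
\[|\langle\Delta(x),a\otimes b\rangle|\leq\hgt(x)\,\|a\|_2\,\|b\|_2.\]
Choose a finite sum $\Omega_0=\sum_ia_i\otimes b_i$ with $\|\Omega_0\|\leq1$ and $\|\Omega-\Omega_0\|_2\leq1/4$.
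Then for every $g\in W$,
\[\frac12\leq\big|\big\langle\Delta(u_g),\,\Omega_0(c(g)\otimes u_{\sigma(g)})\Omega_0^*\big\rangle\big|\leq\hgt(u_g)\Big(\sum_i\|a_i\|\,\|b_i\|\Big)^2.\]
So $\inf_g\hgt(u_g)>0$.
Theorem~3.1 of~\cite{IPV} states that for icc groups with $L(W)=L(H)$, this inequality implies that $\{\zeta u_g\}$ and $\{\zeta u'_k\}$, with $|\zeta|=1$, are unitarily conjugate groups.
This is (1).

(2) Given $\theta\in\Aut(M)$, take $\cN=\cB(\ell^2W)$, $\pi_1(g)=\theta(u_g)$ and $\pi_2=\rho$.
Lemma~\ref{le:untwist}, with $B=\C$, shows that up to an inner automorphism $\theta(u_g)=\chi(g)u_{\sigma(g)}$, for a character $\chi$ and some $\sigma\in\Aut(\Gamma)$.
The characters of $W$ form the group $\{\pm1\}^V$.

Suppose an automorphism of this form is conjugation by $\Omega$.
The moduli of the Fourier coefficients of $\Omega$ are invariant under $k\mapsto\sigma(g)kg^{-1}$.
So for each $k$ in the support of $\Omega$, the map $\sigma$ agrees with conjugation by $k$ on a subgroup of finite index.
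Since $W$ is icc, they agree everywhere.
Passing to the abelianization gives $\sigma=1$, and then $k=1$.
Thus $\Omega$ is a scalar and $\chi=1$.

(3) Suppose $M\cong zMz$ with $\tau(z)=t$.
Then $\mathcal H=zL^2(M)$ is an $M$-bimodule of left dimension $t_1=1/t$ and right dimension $t_2=t$.
Let $\pi_1$ and $\pi_2$ be the resulting representations of $W$.
Fix a separable $\mathrm{II}_1$ factor $D$, and let $\cN=D\vt\cB(\mathcal H)$ with its product trace.
This is the commutant of the right action of $D$ on $L^2(D)\otimes\mathcal H$.
Modules over a $\mathrm{II}_1$ factor are classified by dimension.
So as a module for $D$ and $\pi_i$, this space is isomorphic to $\mathcal H_i\otimes\ell^2W$, where $\mathcal H_i$ is a right $D$-module of dimension $t_i$.
Hence $\cN$ is a coupling, and $\pi_i$ has a fundamental domain of trace $t_i$.
By Theorem~\ref{th:coupling}, $\sum_\sigma d(1,\sigma)$ is a fundamental domain for both representations.
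So $t_1=t_2$, and $t=1$.
\end{proof}

\section{Sturdiness of random graphs}\label{se:random}
We work in the complement $G=\oG$, which is distributed as $G(n,q)$ with $q=1-p$.
In this section adjacency and connectedness refer to $G$, and $\lambda=nq$.
Let $\St(S)=V\setminus S^\perp$ be the set $S$ together with its neighbors.
Say that $S$ \emph{dominates} $x\notin S$ if all neighbors of $x$ lie in $\St(S)$.

We assume throughout that $\lambda\geq\log(n)+\log(\log(n))+\omega(n)$.
It is classical that $G$ is then a.a.s.\ connected with minimum valence at least two; see~\cite{Bollobas}.

\subsection{Large complementary density}

\begin{proposition}\label{pr:dense}
If $nqp^5\geq100\log(n)$, then $\Gamma$ is a.a.s.\ sturdy.
\end{proposition}

\begin{proof}
Fix $S$ with $|S|\leq5$.
The number $m=|S^\perp|$ is binomial, and its mean $\mu$ satisfies $q\mu\geq99\log(n)$ for large $n$.
By Chernoff's bound, $m\geq\mu/2$ except with probability $e^{-\mu/8}\leq n^{-12}$.
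Condition on the edges meeting $S$, and assume $m\geq\mu/2$.
Then $qm\geq49\log(n)$, and the other edges are still independent.
The probability that $S^\perp$ is disconnected is at most
\[\sum_{1\leq k\leq m/2}n^ke^{-qkm/2}=O(n^{-23}).\]
The probability that some $x\notin S$ has no neighbor in $S^\perp$ is at most $ne^{-q(m-1)}=O(n^{-48})$.
There are only $O(n^5)$ sets $S$.
\end{proof}

\subsection{Counting near the threshold}
Now suppose that $\lambda=O(\log(n))$.
Counting spanning trees shows that the expected number of small sets is $O(n\lambda^4)$.
For a union bound over these sets to succeed, we must use the edges that attach a bad configuration to $\St(S)$.
This is the device behind Day's count of \emph{proper} star separations~\cite{Day}.

\begin{proposition}\label{pr:nodomination}
A.a.s.\ no small set dominates a vertex.
\end{proposition}

\begin{proof}
We may assume that each vertex has two neighbors.
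So we count small sets $S$, with a spanning tree, together with a dominated vertex $x$ and two of its neighbors $y_1,y_2$.
Each $y_i$ either lies in $S$, which contributes a factor $O(q)$, or lies outside $S$ and has an edge to $S$, which contributes $O(nq^2)$.
Both factors are $O(\lambda q)$.
None of the remaining vertices may be adjacent to $x$ without being adjacent to $S$.
This is an independent event, of probability at most $(1-qp^5)^{n-8}=O(e^{-\lambda})$.
The expected count is therefore
\[O\big(n\lambda^4\cdot n\cdot(\lambda q)^2\cdot e^{-\lambda}\big)=O(\lambda^8e^{-\lambda}),\]
which tends to zero.
\end{proof}

\begin{proposition}\label{pr:noseparation}
A.a.s.\ $S^\perp$ is connected and has at least three vertices for every small set $S$.
\end{proposition}

\begin{proof}
A.a.s.\ the maximum valence of $G$ is $O(\log(n))$, so we may assume that $|\St(S)|\leq\log(n)^2$ for every small $S$.
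Then $m=|S^\perp|\geq n-\log(n)^2$.
If $S^\perp$ is disconnected, it has a component $K$ with $k\leq m/2$ vertices.
By Proposition~\ref{pr:nodomination} we may assume that $k\geq2$.
Since $G$ is a.a.s.\ connected, we may also assume that an edge joins $K$ to $\St(S)\setminus S$.

Condition on the edges meeting $S$.
Choosing a spanning tree of $K$ and one such edge, we see that the expected number of these components of size $k$ is at most
\[\binom{m}{k}k^{k-2}q^{k-1}\cdot kq\log(n)^2\cdot(1-q)^{k(m-k)}\leq\log(n)^2\big(e\lambda\,e^{-q(m-k)}\big)^k.\]
For $k=2$ we have $q(m-k)=\lambda-o(1)$, and the bound is at most $n^{-2+o(1)}$.
For $3\leq k\leq m/2$ we have $q(m-k)\geq\lambda/2-o(1)$, and the bounds sum to at most $n^{-3/2+o(1)}$.
Multiplying by the expected number $O(n\lambda^4)$ of small sets gives $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:random}]
By passing to subsequences, we may assume that either $\lambda\leq3200\log(n)$ for all $n$, or $\lambda>3200\log(n)$ for all $n$.
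In the first case, apply Propositions~\ref{pr:nodomination} and~\ref{pr:noseparation}.
In the second case, Proposition~\ref{pr:dense} applies: if $p\geq1/2$ then $nqp^5\geq\lambda/32>100\log(n)$, and if $p\leq1/2$ then~\eqref{eq:range} gives $nqp^5\geq(243/2)\log(n)$.
\end{proof}

\end{document}
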